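# THE FIRST CORRECTION TO FEDER'S LAW FOR RANDOM SEQUENTIAL ADSORPTION OF DISCS

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

The late-time coverage in random sequential adsorption of discs is determined to second order. It is proved that $\theta(t)=\theta(\infty)-c_1t^{-1/2}-c_2t^{-1}+o(t^{-1})$ with $c_1>0$, both in the plane and uniformly over large periodic systems. Thus no logarithmic or fractional term lies between Feder's term and $1/t$. The holes are classified by the time at which they become isolated, and the main step is a bound on the probability of late isolation. Nothing is assumed about the distribution of hole sizes.

## 1. Introduction

In random sequential adsorption (RSA), particles are offered to a surface at random positions, and each stays for ever unless it overlaps an earlier one.$^1$ For equal discs, Feder$^2$ observed that
$$\theta(\infty)-\theta(t)\approx c\,t^{-1/2}.\tag{1}$$
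Wang$^3$ reached jamming with an event-driven algorithm. He measured the reciprocal of the exponent as $2.0008\pm0.0016$, with $c=0.300\pm0.002$ and $\theta(\infty)\approx0.547069$. Later algorithms generate saturated packings in linear time$^4$ and in higher dimensions,$^5$ and finite-size effects have been measured.$^6$

Pomeau$^7$ and Swendsen$^8$ derived Eq. 1 by assuming that late holes are isolated and that their linear size has a finite, nonzero density at zero. Hinrichsen, Feder and Jøssang$^9$ identified holes with Voronoi vertices. We use both pictures. On the rigorous side, Penrose$^{10}$ proved that the jamming limit exists, and Schreiber, Penrose and Yukich$^{11}$ proved exponential stabilization and a central limit theorem. None of these works determines the error in Eq. 1.

The order of that error is not evident. The probability density of a history varies on the scale of every small hole present, and summing over these scales threatens a factor $\ln t$. Thin holes between nearly tangent circles threaten another. We show that neither occurs. Discs have unit diameter, attempts arrive at unit rate per unit area, and $\theta$ is the mean coverage.

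**Theorem.** *There are constants $c_1>0$ and $c_2$ such that, in the plane,*
$$\theta'(t)=\tfrac12c_1t^{-3/2}+c_2t^{-2}+o(t^{-2}),\tag{2}$$
*and hence*
$$\theta(\infty)-\theta(t)=c_1t^{-1/2}+c_2t^{-1}+o(t^{-1}).\tag{3}$$
*There is $L_0$ such that the same holds on every $L\times L$ torus with $L\ge L_0$. The remainders are uniform in $L$, and the coefficients converge to those of the plane.*

## 2. Standard RSA and Sealed Holes

We work on the torus until the last step. The notation $x\lesssim y$ means $x\le Cy$ with an absolute constant, and $c$ denotes small positive absolute constants. For a power of two $b$, we write $x\sim b$ if $b/2<x\le b$.

Let $B(x,r)$ be a closed disc, $B_r=B(0,r)$ and $\Lambda=B_{12}$. Let $Q$ be the unit square centred at $0$. A configuration is *admissible* if its centres are at least $1$ apart. Then $\Lambda$ holds at most $N$ centres, for an absolute $N$.

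Attempts form a Poisson process, and $X_t$ is the set of accepted centres. Put
$$F_t(y)=\operatorname{dist}(y,X_t)-1,\qquad A_t=\{F_t\ge0\},\qquad \Phi(t)=P(0\in A_t).$$
Thus $A_t$ is the available set, and $\theta'=\pi\Phi/4$.

A *history* up to time $s$ lists the centres with their arrival times. An admissible history has density $\exp(-\int_0^s|A_r|\,dr)$. After the centres outside $\Lambda$ are integrated out, the density becomes
$$f_\Lambda=e^{-Y}G(\eta),\qquad Y=\int_0^s|A_r\cap B_{11}|\,dr,\qquad 0\le G\le1,\tag{4}$$
where $\eta$ is the history in $\Lambda\setminus B_{10}$. To see that $G\le1$, replace $|A_r\setminus B_{11}|$ by $|A_r\setminus\Lambda|$ in its integrand, and require only that each exterior centre avoid earlier centres. The result is the probability density of adsorption outside $\Lambda$ with prescribed arrivals inside.

The bound $e^{-Y}$ holds likewise in larger windows. Integrating out the arrival times gives
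$$P(X_s\cap\Lambda\in E)\le s^N\operatorname{Leb}(E)\qquad(s\ge1),\tag{5}$$
where $\operatorname{Leb}$ is Lebesgue measure on labelled configurations, summed over their sizes.

To measure how isolated the available area near a point $\zeta$ is, define
$$U_s(\zeta)=\max\bigl\{\min(F_s(y),F_s(y')):\ |y-\zeta|\le1\le|y'-\zeta|,\ |y-y'|\le1\bigr\}.$$
If $U_s(\zeta)<0$, the set $A_s\cap B(\zeta,1)$ is *sealed*: no arrival outside it can change it. An available $\zeta$ then survives a further time $\tau$ with probability exactly $e^{-\tau V_s(\zeta)}$, where $V_s(\zeta)=|A_s\cap B(\zeta,1)|$.

From now on $s=1,4,16,\dots$ and $\kappa_s=s^{-1/2}/20$. Let $\chi_s$ be $-U_s/\kappa_s-1$ truncated to $[0,1]$, and put $\chi_{1/4}=0$. Then $\xi_s=\chi_s-\chi_{s/4}\ge0$. It is Lipschitz in $\zeta$ and in the positions of the centres, with constant $O(s^{1/2})$. Taking $y'=y$ shows that
$$\chi_s(\zeta)>0\ \Longrightarrow\ F_s<0\ \text{ within distance }\kappa_s\text{ of }\partial B(\zeta,1).\tag{6}$$

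Let $s_*$ be the largest $s\le t/4$. The Markov property gives
$$\Phi(t)=\sum_{s\le s_*}\Phi_s(t-s)+\mathbb E\bigl[1-\chi_{s_*}(0);\,0\in A_t\bigr],\tag{7}$$
$$\Phi_s(\tau)=\mathbb E\bigl[\xi_s(0)e^{-\tau V_s(0)};\,0\in A_s\bigr].$$
We shall expand each $\Phi_s$ with errors summable in $s$.

## 3. Geometry of Small Holes

Null sets of configurations are ignored. A local maximum $z$ of $F$ is called a *peak*, and $F(z)$ is its *depth*. It is the circumcentre of an acute triangle of centres whose circumdisc contains no other centre.

**Lemma 1.** *There is a small $h_0>0$ with the following property. From any $y$ with $|F(y)|\le h_0$ there is a path, along which $F$ increases, to a point $z$ that is a peak or has $F(z)=h_0$. Moreover $|z-y|^2\lesssim F(z)-F(y)$.*

*Proof.* Move away from the nearest centre until a Voronoi edge is met. Follow the edge away from the midpoint of its two centres. At a vertex with an obtuse triangle, continue along the edge dual to the longest side.

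On a straight piece of length $l$, $(1+F)^2$ increases by at least $l^2$. No edge is used twice, so there are boundedly many pieces within $B(y,1)$. Cauchy–Schwarz gives the estimate, and also keeps the path inside $B(y,1)$ if $h_0$ is small. ∎

Let $z$ be a peak of depth $h\in(0,h_0]$. Write each centre as $p=z+(1+g_p)u_p$ with $|u_p|=1$, so that $g_p\ge h$. The convex set
$$P_z=\{y:\ |y-z|\le\sqrt h,\ (y-z)\cdot u_p\le g_p\text{ for all }p\}$$
satisfies $B(z,h)\subset P_z\subset A$. For $K\ge1$,
$$|y-z|^2\le Kh,\quad F(y)\ge-Kh\ \Longrightarrow\ y\in z+3K(P_z-z),\tag{8}$$
because expanding $|y-p|^2\ge1-2Kh$ gives $(y-z)\cdot u_p\le g_p+3Kh/2$.

Let $u=(u_1,u_2,u_3)$ be the directions of the triangle $\sigma$ of $z$. Let $\alpha$ be the distance from $0$ to the nearest side of the triangle $u$, and $e$ the outer normal of that side. Thin holes have small $\alpha$. Put
$$g=\min_{p\notin\sigma}g_p,\qquad\beta=\max(\alpha,\sqrt h,h/g).$$
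Since $P_z$ contains $B(z,h)$ and $z+(h/\beta)e$,
$$|P_z|\ge h^2/\beta.\tag{9}$$

Fix $c_0=\min(h_0,1/100)$. For $h\le c_0\alpha^2$, let $\Gamma$ be the part of $B(z,\alpha)$ not excluded by the three centres of $\sigma$. It contains the triangle $\{(y-z)\cdot u_i\le h,\ i=1,2,3\}$, and its points obey
$$\alpha|y-z|\le\max_i\,(y-z)\cdot u_i\le h+\tfrac12|y-z|^2 .$$
Therefore
$$\Gamma\subset B(z,2h/\alpha),\qquad S:=|\Gamma|=\nu(u)h^2\bigl(1+O(h/\alpha^2)\bigr).\tag{10}$$
Here $\nu(u)$ is the sum of the tangents of the three half-angles between the $u_i$. It is comparable to $1/\alpha$.

We also need some volume estimates. Consider any triple $\sigma$ with sides at least $0.9$ and circumradius $1+h(\sigma)\in[0.9,1.1]$. Its area is bounded below. So its circumcentre $z(\sigma)$, the number $h(\sigma)$ and its three directions are smooth coordinates with bounded distortion. If $\mu_p$ are the barycentric weights of $z(\sigma)$, then
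$$\nabla_p\,h(\sigma)=\mu_pu_p.\tag{11}$$
For an acute triangle, $\alpha/2\le\mu_p\le1/2$.

Let $\rho_E(\lambda)$ be the largest fraction of a dyadic cube of side $\lambda$ occupied by a set $E$ of labelled configurations in $\Lambda$. Given $s$ and $H$, put
$$\|E\|=\sup_{\lambda\le s^{-1/2}}\lambda(H+\lambda)\rho_E(\lambda).$$

**Lemma 2.** *Suppose each configuration in $E$ has a peak, with triangle $\sigma$, of depth in $(0,H]$, where $H\le2h_0$. Then the following bounds hold up to constants.*

| Further condition | Bound on $\Vert E\Vert$ | Bound on $\operatorname{Leb}(E)$ |
|---|---|---|
| (a) none | $Hs^{-1/2}$ | $H$ |
| (b) $\alpha\lesssim b$ | $Hb$ | $Hb$ |
| (c) $\alpha\lesssim b$, and another centre is within $w$ of the circumcircle | $Hw$ | $Hbw$ |
| (d) a vertex of $\sigma$ is at a distance in $[1-w,1+w]$ from some centre | $Hw$ | $Hw$ |
| (e) $\alpha\sim b$, and a triple $\sigma'\ne\sigma$ has $\lvert h(\sigma')\rvert\le w\le 2h_0$ | $Hw/b$ | $Hw$ |

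*For the last entry we also require that $\sigma'$ is acute and that $h(\sigma),|h(\sigma')|\le c_0\alpha^2$.*

*Proof.* In a cube of side $\lambda$, the condition on $h(\sigma)$ leaves a fraction $\lesssim\min(1,H/\lambda)$. Each further condition in (b)–(d) restricts either an angle of $\sigma$ or the position of another centre, and leaves a further fraction $\lesssim b/\lambda$ or $\lesssim w/\lambda$. This proves (a)–(d).

For (e), integrate first over a vertex of $\sigma$ not in $\sigma'$. The function $h(\sigma)$ is algebraic of bounded degree, and by Eq. 11 its gradient in this vertex is $\gtrsim b$. So the fraction left is $\lesssim\min(1,H/(b\lambda))$. A vertex of $\sigma'$ with weight at least $1/3$ then gives the factor $w/\lambda$.

For the last entry, we show that some vertex of $\sigma'\setminus\sigma$ has weight $\gtrsim b$. If there are two or more such vertices, their weights sum to at least $1/2$. Otherwise the triangles share a side. This side is at distance at least $\alpha$ from $z(\sigma)$, hence at least $\alpha/2$ from $z(\sigma')$ by Pythagoras, and the claim follows. Integrating over that vertex gives $w/b$, and then (b) applies. ∎

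## 4. Probability of Late Sealing

Let $D_s$ be the event that $\chi_{s/4}(\zeta)<1$ for some $\zeta\in A_s\cap B_2$.

**Proposition.** *There is $\delta\in(0,1/2)$ such that, if every configuration in $E$ has a peak in $B_2$ of depth in $(0,H]$, with $H\le2h_0$, then*
$$P(D_s,\ X_s\cap\Lambda\in E)\lesssim s^{-\delta}\|E\|.\tag{12}$$

*Proof.* Taking $\lambda=s^{-1/2}$ shows that $\operatorname{Leb}(E)\lesssim s\|E\|$. By Eq. 5 we may assume $s$ large. We may also discard any event on which the positions in $\Lambda$ have density $O(s^{-2})$.

An absolute integer $M\ge10$ is fixed in part (2). We then put $\gamma=M^{-N-2}$, choose $R$ as in part (1), and take $L_0=10(R+20)$.

**(1) Reduction to a bounded region.** By Eq. 4 in a larger window, the event $\int_0^s|A_r\cap B_{R+20}|\,dr>\ln^2s$ has density at most $s^{O(1)}e^{-\ln^2s}$. We discard it. Since $B(y,F_r(y))\subset A_r$, we now have
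$$F_r\le r^{-1/2}\ln s\quad\text{on }B_{R+19},\qquad s^{\gamma^2}\le r\le s.\tag{13}$$

For $s'\in\{s,s^\gamma\}$, consider the $N+1$ disjoint intervals
$$(T,T^M],\qquad T=(s')^{M^{-k}},\quad 2\le k\le N+2.$$
Any given disc of radius $12$ receives no centre during one of them. Call that interval *quiet*.

Suppose $A_{s^\gamma}$ meets $B(x,1)$, with $x\in B_R$. Take a quiet interval for $B(x,12)$ and $s'=s^\gamma$. By Eq. 13 at time $T^M$ and Lemma 1, three mutually admissible attempts made in $B(x,4)$ before $T$ have $|h(\sigma)|\le T^{-M/2}\ln s$. Such attempts exist, for one of the possible $T$, with probability
$$\lesssim\sum_TT^{3-M/2}\ln s\lesssim s^{-\gamma^2}.$$
These events are independent for disjoint discs $B(x,4)$.

Let $\mathcal C_r$ consist of the points of $A_r$ joined to $A_r\cap\Lambda$ by chains in $A_r$ with steps at most $1$. It decreases with $r$. If $\mathcal C_{s^\gamma}$ leaves $B_R$, the event above occurs at $R/20$ or more lattice points whose discs are disjoint from each other and from $\Lambda$. The attempts in $\Lambda$ are independent of these events. So the positions in $\Lambda$ then have density at most $C(R)s^{N-\gamma^2R/20}$. We choose $R$ large and discard this event too.

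**(2) Late sealing forces three coincidences.** Let $Z_n$ be the set of admissible $n$-tuples in $\Lambda$ for which there are $z,z',z''\in B_5$, each at distance exactly $1$ from three of the centres, with
$$|z-z'|\le1,\qquad|z'-z''|\le1,\qquad|z-z''|\ge1.$$
This compact semialgebraic set has codimension at least $3$. To count dimensions, note that a centre lying on $k\le2$ distinct prescribed unit circles loses $k$ dimensions.

- If $z'$ equals $z$ or $z''$, then $|z-z''|=1$. There are three parameters and six incidences.
- Otherwise there are six parameters and nine incidences. At most one centre lies on all three circles, and it loses only two dimensions. But then $z,z',z''$ have circumradius $1$, which removes a parameter.

On $D_s$ there are points $\zeta,y,y'$, placed as in the definition of $U$, at which $F_{s/4}>-2\kappa_{s/4}$. Take a quiet interval for $\Lambda$ and $s'=s$, and ascend from these points in $X_T$. By Lemma 1 and Eq. 13, $X_T\cap\Lambda$ satisfies the conditions defining $Z_n$ up to errors $T^{-M/5}$. For large $s$, compactness rules this out if $Z_n$ is empty.

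We use two standard facts. A continuous semialgebraic function $v$ on a compact semialgebraic set, with nonempty zero set $Z$, obeys $\operatorname{dist}(\cdot,Z)\le C|v|^c$ for some $C,c>0$.$^{12}$ The $a$-neighbourhood of a bounded semialgebraic set of codimension at least $3$ has volume $O(a^3)$.$^{13}$

Apply the first fact to the least total violation of the conditions. Let $a$ be the power of two with $T^{-N-1}\sim a$. If $M$ is large enough, some $n\le N$ centres that arrived before $T$ form a tuple within $a$ of $Z_n$. Call this event $\mathcal N$. Counting tuples of attempts gives
$$P(\mathcal N)\lesssim T^Na^3\lesssim a^2s^{-\gamma}.\tag{14}$$
There are boundedly many choices of $T$, and we fix one. Note that $s^\gamma\le T\le1/a\le s/4$.

**(3) Smoothing at time $1/a$.** Let $\Omega$ be the union of the dyadic squares of side $a$ that meet $B_{R+10}$. Define a modified process in which an attempt in $B_{R+15}$ is accepted if it is at least $1-4a$ from all centres.

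Take an admissible history up to time $1/a$, and move each centre in $\Omega$ arbitrarily within its square. The result is a possible history of the modified process. The available areas of the two histories differ by $O(a)$ at each time, so their densities differ by a bounded factor. Moreover, Eq. 14 holds for the modified process and for an $O(a)$-neighbourhood of $Z_n$.

Consequently, for any nonnegative function $\Theta$ of $X_{1/a}\cap\Omega$,
$$\mathbb E[\Theta;\mathcal N]\lesssim a^2s^{-\gamma}\max\langle\Theta\rangle.\tag{15}$$
The bracket averages over centres that are independent and uniform in prescribed squares of side $a$. The maximum is over the choices of boundedly many squares.

**(4) The later arrivals.** Arrivals outside $\mathcal C=\mathcal C_{1/a}\subset B_R$ affect neither $\mathcal C$ nor $X_s\cap\Lambda$, and we ignore them. Let $y_1,\dots,y_m$ be the arrivals in $\mathcal C$ during $(1/a,s]$. Their number is bounded. Let $v_i$ be the available area in $\mathcal C$ just before $y_i$ arrives. Integrating out the waiting times bounds the joint density of the $y_i$ by $\prod_i\min(s,1/v_i)$.

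Let $F^{(i)}$ be the function $F$ for the centres $X_{1/a}\cap\Omega$ and $y_1,\dots,y_{i-1}$. Ascend from $y_i$ to a peak $z_i$, with triangle $\sigma_i$ and depth $h_i=o(1)$. Let $w_i$ be the least power of two that is at least $\max(h_i,1/s)$. Define a probability density on the plane by
$$k_i=\frac{\Delta_i^{-3}}{\int\Delta_i^{-3}},\qquad\Delta_i(y)=w_i+|y-z(\sigma_i)|^2+\max\bigl(0,-F^{(i)}(y)\bigr).$$

Lemma 1 gives $\Delta_i(y_i)\lesssim w_i$. If $w_i=1/s$, then $\int\Delta_i^{-3}\lesssim w_i^{-3}/s$. Otherwise Eq. 8 gives $|\{\Delta_i\le Kw_i\}|\lesssim K^2|P_{z_i}|\le K^2v_i$, so that $\int\Delta_i^{-3}\lesssim w_i^{-3}v_i$. In both cases
$$\min(s,1/v_i)\lesssim k_i(y_i).\tag{16}$$

With the labels $\sigma_i$ and the scale $w_i$ fixed, $k_i(y_i)$ changes by at most a bounded factor under either of the following moves.

- **(A)** All points move by $O(w_i)$.
- **(B)** One point outside $\sigma_i\cup\{y_i\}$ moves while staying at least $1.01$ from $z(\sigma_i)$.

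For (B), the function $\Delta_i$ changes only where $|y-z(\sigma_i)|\ge0.01$, and there by at most $1$.

We extend the list $(\sigma_i,w_i)$ by one or two entries that carry no new point. If some $y_i$ arrives after $s/4$, then $w_i\lesssim s^{-1/2}\ln s$ by Eq. 13. If none does, ascend in $X_s$ from the points $\zeta,y'$ of part (2). The two peaks reached are at least $1-o(1)$ apart, so one of them is at least $1/3$ from the peak supplied by $E$. Append its triangle, with a dyadic scale of order $s^{-1/2}\ln s$.

In either case, putting $\lambda=\min(a,s^{-1/2},w_1,w_2,\dots)$, we have
$$\min(a,w_1,w_2,\dots)\lesssim\lambda\ln s.\tag{17}$$
Finally, append the triangle supplied by $E$, with a dyadic scale of order $H+\lambda$.

Every entry now satisfies $|h(\sigma_i)|\lesssim w_i$. Any two listed peaks are at least $1/3$ apart, because $y_i=z_i+o(1)$ and later peaks are at least $1-o(1)$ from $y_i$.

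**(5) Two constraints count independently.** For $i<j$,
$$\sum_{p\in\sigma_j}\mu_p|p-z_i|^2=(1+h(\sigma_j))^2+|z_j-z_i|^2\ge1.1 .$$
Hence $\sigma_j$ has a vertex $q$ with $\mu_q\gtrsim1$ and $|q-z_i|\ge1.02$. (If $|z_j-z_i|>3$, take the heaviest vertex.) This vertex is not in $\sigma_i\cup\{y_i\}$.

Confine each point to a dyadic square of small fixed side. Throughout the resulting cell, the triples remain nondegenerate and $|q-z(\sigma_i)|\ge1.01$. By Eq. 11, one partial derivative of $h(\sigma_j)$ in $q$ stays bounded away from zero. There are $(\ln s)^{O(1)}$ choices of cell, labels and scales, and we fix one.

Give the cell the density obtained by multiplying the uniform densities of part (3) by the $k_i(y_i)$. Let $p_j(K)$ be the mass of
$$\{|h(\sigma_i)|\le Kw_i\text{ for all }i\le j\},$$
using only the initial points and the $y_i$ with $i<j$. Put $p_0=1$. Let $w'\le w''$ be the two smallest of $a,a,w_1,\dots,w_{j-1}$. We claim that, for bounded $K$,
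$$p_j(K)\lesssim\min(1,w_j/w'')\,p_{j-1}(K+C).\tag{18}$$

At most one $i<j$ has $w_i<w''$. Choose $q\in\sigma_j$ for that $i$ as above, or take the heaviest vertex if there is no such $i$. Hold the other points fixed, and let $q$ range over a dyadic square of side $w''$.

By (A) and (B), the density is constant on this square up to a bounded factor. If the earlier constraints hold at one point of the square, they hold on all of it with $K+C$ in place of $K$. The $j$th constraint holds on a fraction $\lesssim\min(1,w_j/w'')$. Summing over squares, and integrating out $y_{j-1}$ if it exists, proves Eq. 18.

Adding $w_j$ to the list multiplies the product of its two smallest members by exactly $\min(1,w_j/w'')$. By iteration and Eq. 17, the set on which all constraints hold has mass
$$\lesssim a^{-2}\lambda(H+\lambda)\ln s .$$

Every dyadic cube of side $\lambda$ that meets our event lies in such a set, with a larger $K$. By (A), the density is constant on the cube up to a bounded factor. The event occupies a fraction $\lesssim\rho_E(\lambda)$ of it, after summing over the possible sets of labels in $\Lambda$. Thus the mass of the event is $\lesssim a^{-2}\|E\|\ln s$.

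Equations 15 and 16 now give Eq. 12 with $\delta=\gamma/2$. ∎

## 5. Asymptotic Results

Below, $H,b\le1$ run over powers of two, and $\tau\ge s$. Put $\epsilon_b=\min(s^{-\delta/2},s^{N+1}b)$. Its first entry will come from the Proposition and its second from Eq. 5. We use repeatedly that
$$\sum_b\epsilon_b\lesssim s^{-\delta/3},\qquad\sum_H\frac{H^2}{b}\,e^{-c\tau H^2/b}\lesssim\frac1\tau.\tag{19}$$

Call a peak $z$ of $X_s$ *simple* if $0<h\le c_0\alpha^2$ and $F_s<0$ on $\{\alpha\le|y-z|\le1\}$. Let $n_s(h,u)$ be the density in $(h,u)$ of simple peaks in $Q$, weighted by $\xi_s(z)$. Put $\psi(x)=xe^{-x}$.

**Lemma 3.**
$$\Phi_s(\tau)=\frac1\tau\iint n_s(h,u)\,\psi(\tau S)\,dh\,du+O(s^{-\delta/3}\tau^{-2}).$$

*Proof.* Assign each $\zeta\in A_s$ with $\chi_s(\zeta)>0$ to the deepest peak in $B(\zeta,1)$. By translation invariance,
$$\Phi_s(\tau)=\mathbb E\sum_{z\in Q}\ \int_{\zeta\text{ assigned to }z}\xi_s(\zeta)e^{-\tau V_s(\zeta)}\,d\zeta.\tag{20}$$
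We compare the term of $z$ with $\xi_s(z)Se^{-\tau S}$ if $z$ is simple, and with $0$ otherwise. Both vanish off $D_s$. Peaks deeper than $h_0$ contribute $O(e^{-c\tau})$.

Cover $B_2$ by squares of diameter below $1$. On each square, $V_s$ is at least the available area of that square. Hence $\int_{A_s\cap B_2}e^{-\tau V_s/2}\lesssim1/\tau$. Also $V_s(\zeta)\ge|P_z|$ for assigned $\zeta$, by Eq. 6. By Eqs. 9 and 10, both terms for a peak with $h\sim H$ and $\beta\sim b$ are therefore
$$\lesssim\tau^{-1}e^{-c\tau H^2/b}.\tag{21}$$

Three kinds of peak are removed, in this order.

1. *$g\le2h/\beta$.* By Lemma 2(c) and Eqs. 5 and 12, these occur together with $D_s$ with probability $\lesssim\epsilon_bH^2/b$.
2. *$h>c_0\alpha^2$.* Now $\beta$ is comparable to $\sqrt h$. By Lemma 2(b) the probability is $\lesssim s^{-\delta}H^{3/2}$, and $\sum_HH^{3/2}e^{-c\tau H^{3/2}}\lesssim1/\tau$.
3. *Another peak in $B(z,2)$ has depth in $[0,h]$.* Now $\beta=\alpha$. By Lemma 2(e) the probability is $\lesssim\epsilon_bH^2/b$.

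By Eqs. 19 and 21, all three fit into the stated error.

For the remaining peaks, $\beta=\alpha$ and $g>2h/\alpha$, so $\Gamma\subset A_s$. Suppose first that $h/\alpha<\kappa_s/4$. If $\zeta$ is assigned to $z$, then $A_s\cap B(\zeta,1)$ is connected, since each component contains a peak of depth in $[0,h]$. So this set lies in $\Gamma$, and Eq. 6 shows that $z$ is simple. Conversely, if $z$ is simple, Eq. 6 shows that every $\zeta\in\Gamma$ with $\chi_s(\zeta)>0$ is assigned to $z$ and has $V_s(\zeta)=S$.

The two terms thus differ only through $\xi_s(\zeta)-\xi_s(z)$. Their difference is bounded by Eq. 21 times $s^{1/2}H/b$. This bound holds trivially when $h/\alpha\ge\kappa_s/4$. The probability of such a peak together with $D_s$ is $\lesssim\min(Hs^{-1/2-\delta},s^NHb)$. Its product with $s^{1/2}H/b$ is again $\lesssim\epsilon_bH^2/b$. ∎

The next lemma supplies, with a rate, the regularity at zero size that the heuristic derivations assume.

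**Lemma 4.** *Let $\operatorname{Var}_H$ denote total variation over $0<h\le\min(H,c_0\alpha^2)$. Then*
$$\int_{\alpha\sim b}\operatorname{Var}_Hn_s(\cdot,u)\,du\lesssim\epsilon_bH/b.\tag{22}$$
*In particular $n_s(0,u)=\lim_{h\downarrow0}n_s(h,u)$ exists for almost every $u$, and*
$$\int n_s(0,u)\,du\lesssim s^{-1/2-\delta},\qquad\int_{\alpha\sim b}n_s(0,u)\,du\lesssim b\,\epsilon_b.\tag{23}$$

*Proof.* Fix $z$, $u$, all arrival times and all other centres. Increasing $h$ moves the three vertices radially. The integrand of $n_s$ is
$$W(h)=J(h,u)\,G(\eta)\,e^{-Y}\xi_s(z)\,\mathbf 1\{\text{admissible, }z\text{ a simple peak}\},$$
where the Jacobian $J$ has $|\partial_h\ln J|\lesssim1$. The factor $G$ does not change. The indicator is semialgebraic, so $W$ is Lipschitz apart from finitely many jumps.

*The factors $J$ and $\xi_s$.* Their derivatives are $O(s^{1/2})$ and contribute only on $D_s$. They give $\lesssim s^{1/2}\min(Hs^{-1/2-\delta},s^NH)$.

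*The factor $e^{-Y}$.* The derivative of $|A_r\cap B_{11}|$ is bounded by the length of the three moving unit circles on $\partial A_r$. Hence $|\partial_hY|\le6\pi s$, and the contribution is $\lesssim s^{N+1}H$.

For the other bound, let $w$ be the minimum of $h_0$ and of $|h(\sigma')|$ over triples $\sigma'\ne\sigma$ in $X_s\cap B_{10}$. Ascend in $X_r$ from a point of these arcs.

- If the ascent reaches depth $h_0$, then $|A_r\cap B_{11}|\gtrsim1$, which bounds the whole length.
- Otherwise it reaches a peak $z'$. By Eq. 8 the point lies in a bounded dilate of $P_{z'}$, so the arcs leading to $z'$ have length at most a constant times the perimeter of $P_{z'}$.

This perimeter is $\lesssim h/\alpha$ if $z'=z$. Otherwise it is at most $2|P_{z'}|/w$, because $P_{z'}$ is convex and contains a disc of radius $w$. Integrating over $r$, we obtain
$$|\partial_hY|\lesssim\min(s,Y/w)+sh/\alpha .$$

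The event $Y>\ln^2s$ contributes $\lesssim H/s$ by Eq. 4. Off it, $h\le s^{-1/2}\ln s$. Apply Lemma 2(e) at each dyadic scale of $w$ between $1/s$ and $h_0$, and apply Lemma 2(a) to the case $w=h_0$ and to the last term. With Eq. 12, the total is $\lesssim s^{-\delta}(\ln2s)^3H/b$.

*Jumps.* A jump needs $\xi_s(z)>0$ and one of three events:

- a vertex of $\sigma$ comes into contact with a centre;
- another centre crosses the circumcircle;
- the maximum of $F_s$ on $\{\alpha\le|y-z|\le1\}$ passes through zero.

In the last case $F_s<0$ on both boundary circles, by Eqs. 6 and 10, so the maximum is another peak.

For $h$ within $\varepsilon$ of a jump, the configuration therefore lies in a set $E_\varepsilon$ of type (d), (c) or (e) in Lemma 2, with $w=O(\varepsilon)$. The sum of the jumps is at most $\liminf_{\varepsilon\to0}\varepsilon^{-1}\int W\mathbf 1_{E_\varepsilon}\,dh$. Fatou's lemma and Eqs. 5 and 12 bound its integral by a constant times $\min(s^{-\delta}H/b,s^NH)$. This proves Eq. 22.

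For Eq. 23, apply Eq. 12 with Lemma 2(a) and (b), divide by $H$, and let $H\to0$. This gives the first bound, and the bound $s^{-\delta}b$ for the second integral.

It remains to bound the second integral by $s^Nb^2$, and we may assume $\alpha\le1/3$. Two vertices have $u_i\cdot e=\alpha$, and the third has $u_i\cdot e<0$. So the point $z+3\alpha e$ is at least $1+h$ from all three. If $z$ is simple, another centre must exclude this point, and that centre lies within $3\alpha$ of the circumcircle. Lemma 2(c) and Eq. 5 finish the proof. ∎

**Lemma 5.** *Put $\varphi_s=\frac{\sqrt\pi}{4}\int n_s(0,u)\,\nu(u)^{-1/2}du$. Then $0\le\varphi_s\lesssim s^{-1/2-\delta}$, and*
$$r_s(\tau):=\tau^2\bigl(\Phi_s(\tau)-\varphi_s\tau^{-3/2}\bigr)=O(s^{-\delta/3}).\tag{24}$$
*For each $s$, $r_s(\tau)$ has a limit $r_s(\infty)$ as $\tau\to\infty$, uniformly in $L$.*

*Proof.* In Lemma 3, replace $n_s(h,u)$ by $n_s(0,u)$. By Eqs. 19 and 22 this costs $O(s^{-\delta/3}\tau^{-2})$. By Eq. 10, for all $h>0$,
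$$\bigl|\psi(\tau S)\mathbf 1\{h\le c_0\alpha^2\}-\psi(\tau\nu h^2)\bigr|\lesssim\frac h{\alpha^2}\,e^{-c\tau h^2/\alpha}.$$
The right side has integral $O(1/(\tau\alpha))$. By Eq. 23, this second replacement costs $O(\tau^{-2}\sum_b\epsilon_b)$. Since $\int_0^\infty\psi(\tau\nu h^2)\,dh=\frac{\sqrt\pi}4(\tau\nu)^{-1/2}$, Eq. 24 follows. The bound on $\varphi_s$ comes from Eq. 23.

Now fix $s$. Equations 4 and 20 give $\Phi_s(\tau)=\int G(\eta)I_\eta(\tau)\,d\eta$, where $I_\eta$ does not depend on $L$. Each use of the Proposition above can be replaced by the Lebesgue bound of Lemma 2, at the cost of a factor depending on $s$. Those bounds integrate only over centres in $B_{10}$, so they hold for fixed $\eta$. Hence, for a bounded function $\varphi(\eta)$,
$$\tau^2\bigl|I_\eta(\tau)-\varphi(\eta)\tau^{-3/2}\bigr|\le C(s).\tag{25}$$

The function $I_\eta$ is a finite sum of integrals of $e^{-Y}\xi_s\,e^{-\tau V_s}$ over bounded semialgebraic sets. Areas bounded by circular arcs are piecewise expressions in algebraic functions and arccosines. So $Y$ and $V_s$ are bounded and globally subanalytic, and so is $e^{-Y}\xi_s$. Thus
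$$I_\eta(\tau)=\tau\int_0^\infty \mathcal M(v)e^{-\tau v}\,dv,$$
where $\mathcal M(v)$, the integral of $e^{-Y}\xi_s$ over $\{V_s\le v\}$, is a finite sum of volumes of bounded, globally subanalytic families.

By the theorem of Comte, Lion and Rolin,$^{14}$ such a volume is a polynomial in globally subanalytic functions of the parameter and their logarithms. In one variable these functions have Puiseux expansions. So $\mathcal M(v)$ has an asymptotic expansion at $0$ in terms $v^q(\ln v)^k$, with $q$ in a discrete set and $k$ bounded. Integrating term by term gives an expansion of $I_\eta$ in terms $\tau^{-q}(\ln\tau)^k$.

A bounded function with such an expansion converges. Therefore $\tau^2(I_\eta-\varphi(\eta)\tau^{-3/2})$ converges for each $\eta$. The space of $\eta$ has finite measure, so by Eq. 25 the convergence holds in $L^1(d\eta)$. Since $0\le G\le1$, $r_s(\tau)$ converges uniformly in $L$. ∎

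*Proof of the Theorem.* With $s=4s_*$, the last term of Eq. 7 is at most $\mathbb E[\,|A_s\cap Q|;D_s]$. The event $Y>\ln^2s$ contributes less than any power of $1/s$. Off it, $|A_s\cap Q|\le s^{-1}\ln^2s$, and if this area is positive there is a peak in $B_2$ of depth in $(0,s^{-1/2}\ln s]$. By Eq. 12 and Lemma 2(a), the term is $O(s^{-2-\delta}\ln^3s)=o(t^{-2})$.

The bound on $\varphi_s$ gives
$$\sum_{s\le s_*}\varphi_s(t-s)^{-3/2}=t^{-3/2}\sum_s\varphi_s+O(t^{-2-\delta}).$$
Lemma 5 and dominated convergence in $s$ now yield, uniformly in $L$,
$$\Phi(t)=t^{-3/2}\sum_s\varphi_s+t^{-2}\sum_sr_s(\infty)+o(t^{-2}).$$
This is Eq. 2, with the absolutely convergent series
$$c_1=\frac\pi2\sum_s\varphi_s,\qquad c_2=\frac\pi4\sum_sr_s(\infty).\tag{26}$$

To see that $c_1>0$, place three centres at distance $1$ from $z$ at mutual angles $120^\circ$. Place three more at distance $1.2$ in the opposite directions. All mutual distances exceed $1$. Every point of the annulus $\frac12\le|y-z|\le\frac32$ is within $30^\circ$ of one of the six directions, and the cosine rule gives $F\le-0.18$ there. Every pair $y,y'$ in the definition of $U$ has a member in this annulus.

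So for all nearby configurations with small $h>0$, the peak is simple and $\xi_1(z)=1$. These histories have density at least $e^{-|\Lambda|}$, since it suffices that the six centres be the only attempts in $\Lambda$ before time $1$. Hence $\varphi_1\ge c$, uniformly in $L$.

Finally, the origin is influenced before time $t$ only through time-ordered chains of attempts with steps at most $1$. The expected number of chains of length $n$ is $(\pi t)^n/n!$. So $\Phi(t)$ converges to its value in the plane as $L\to\infty$.$^{10}$ The coefficients are bounded and the remainder is uniform, so Eq. 2 holds in the plane for any limit point of $(c_1,c_2)$. The expansion determines its coefficients, so they converge. Integration gives Eq. 3. ∎

The Theorem also describes the systematic error in the logarithmic plot of Ref. 3:
$$\log_2[\theta(2t)-\theta(t)]=\log_2\bigl[c_1(1-2^{-1/2})\bigr]-\tfrac12\log_2t+\frac{c_2\,t^{-1/2}}{(2-\sqrt2)\,c_1\ln2}+o(t^{-1/2}).$$
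It further gives an extrapolation to jamming with no fitted parameter:
$$\theta(\infty)=\tfrac13\bigl[\theta(t)-6\,\theta(4t)+8\,\theta(16t)\bigr]+o(1/t).$$

## 6. Conclusion

For discs, the error in Feder's law is $c_2/t+o(1/t)$, uniformly in the size of the system. Two facts exclude logarithms. A hole that is sealed late requires three geometric coincidences rather than two. A thin isolated hole requires an extra disc to cover the opposite cusp.

We have not evaluated the coefficients in Eq. 26, or shown that $c_2\ne0$. A heuristic count suggests the next term. A cusp of length $l$ has area of order $l^3$. It requires one coincidence of precision $l^2$ and two of precision $l$, so its probability is of order $l^4$. This points to a term $t^{-4/3}$, which we leave as a conjecture.

## References

1. J. W. Evans, Rev. Mod. Phys. **65**, 1281 (1993).
2. J. Feder, J. Theor. Biol. **87**, 237 (1980).
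3. J.-S. Wang, *A fast algorithm for random sequential adsorption of discs*, arXiv:cond-mat/9402066 (1994).
4. T. R. Jones and D. R. Karger, *Linear-time Poisson-disk patterns*, arXiv:1107.3013 (2011).
5. G. Zhang and S. Torquato, Phys. Rev. E **88**, 053312 (2013).
6. M. Cieśla and R. M. Ziff, *Boundary conditions in random sequential adsorption*, arXiv:1712.09663 (2017).
7. Y. Pomeau, J. Phys. A **13**, L193 (1980).
8. R. H. Swendsen, Phys. Rev. A **24**, 504 (1981).
9. E. L. Hinrichsen, J. Feder, and T. Jøssang, J. Stat. Phys. **44**, 793 (1986).
10. M. D. Penrose, Commun. Math. Phys. **218**, 153 (2001).
11. T. Schreiber, M. D. Penrose, and J. E. Yukich, Commun. Math. Phys. **272**, 167 (2007).
12. J. Bochnak, M. Coste, and M.-F. Roy, *Real Algebraic Geometry* (Springer, 1998), Sec. 2.6.
13. Y. Yomdin and G. Comte, *Tame Geometry with Application in Smooth Analysis*, Lecture Notes in Mathematics 1834 (Springer, 2004), Ch. 5.
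14. G. Comte, J.-M. Lion, and J.-P. Rolin, Illinois J. Math. **44**, 884 (2000); J.-M. Lion and J.-P. Rolin, Ann. Inst. Fourier **48**, 755 (1998).
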